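\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{reminder}[theorem]{Reminder}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}

\newcommand\PP{{\mathbb P}}
\newcommand\CC{{\mathbb C}}
\newcommand\QQ{{\mathbb Q}}
\newcommand\Qb{\overline{\mathbb Q}}
\newcommand\HH{{\mathbb H}}
\newcommand\cO{{\mathcal O}}
\newcommand\cF{{\mathcal F}}
\newcommand\cK{{\mathcal K}}
\newcommand\cM{{\mathcal M}}
\newcommand\cH{{\mathcal H}}
\newcommand\Fil{\operatorname{Fil}}

\begin{document}

\title[INJECTIVE PLANE MODELS]
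{A DEGREE BOUND FOR INJECTIVE PLANE MODELS OF PROJECTIVE CURVES}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that a smooth complex projective curve which admits an
injective morphism to the plane admits one whose degree is bounded in
terms of its genus $g$. So these curves form a constructible subset of
the moduli space $M_g$. The same holds if a fixed number of
self-crossings is allowed.

We deduce that for every $g\geq 4$ the curves which inject into the
plane lie in a Zariski closed subset of $M_g$ of dimension at most
$2g$. In particular, in every genus $g\geq4$ there are curves defined
over $\QQ$ which are not birational to any cuspidal plane curve. This
range of genera is optimal.
\end{abstract}

\maketitle

\section{Introduction}

Let $C$ be a smooth connected projective curve of genus $g$ over $\CC$.
A {\it plane model} of $C$ is an irreducible curve $\Gamma\subset\PP^2$
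with normalization $C$. We count its self-crossings by
\[
s(\Gamma)=\sum_{p\in\Gamma}\bigl(\#\{\text{branches of $\Gamma$ at }p\}-1\bigr).
\]
So $s(\Gamma)=0$ means that $C\to\PP^2$ is injective, and then $\Gamma$
is called {\it cuspidal}. General projections produce models with many
nodes. It is an old problem to decide which curves have a cuspidal
model.

The problem arose in the study of set-theoretic complete intersections
(cf.\ \cite{Fe}). Piene \cite{Pi} proved that a general canonical curve
of genus $4$ has no cuspidal projection, but this concerns only one
embedding. Whether every curve has a cuspidal model is the
one-dimensional case of a question of G\"orlach
\cite[Question 1.1]{Go}. Ballico and Ventura
\cite[Conjecture 1.2]{BV} conjecture that a very general curve of large
genus has none.

The cuspidal models of a single curve may have arbitrarily large degree
(cf.\ Example~\ref{ex:unbounded}). So, a priori, the curves which have
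such a model form only a countable union of constructible subsets of
$M_g$. Such a union might miss the very general curve and still contain
all curves defined over number fields. Our main result says that
finitely many degrees suffice.

\begin{theorem}\label{thm:A}
Let $g\geq2$ and $s\geq0$. There is an integer $d(g,s)$ such that every
curve of genus $g$ which has a plane model with $s(\Gamma)\leq s$ has
such a model of degree at most $d(g,s)$. These curves form a
constructible subset $M_g(s)\subset M_g$.
\end{theorem}

This is proved as Theorem~\ref{thm:constr}. It turns a count of moduli
into a statement on the Zariski closure of $M_g(0)$.

\begin{theorem}\label{thm:B}
If $g\geq4$, the Zariski closure of $M_g(0)$ has dimension $2g-1$ or
$2g$. Consequently, for $g\geq2$ the following conditions are
equivalent:
\begin{itemize}
\item[(i)] Every curve of genus $g$ injects into $\PP^2$.
\item[(ii)] The curves which inject into $\PP^2$ are Zariski dense in
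$M_g$.
\item[(iii)] $g\leq3$.
\end{itemize}
\end{theorem}

Thus the conjecture of Ballico and Ventura holds with ``general'' in
place of ``very general'', and in all genera in which this is possible.
Working in the Zariski topology also gives examples over the rational
numbers.

\begin{theorem}\label{thm:C}
For every $g\geq4$ there is a smooth projective curve of genus $g$ over
$\QQ$ which admits no injective morphism to the plane, even over $\CC$.
\end{theorem}

These two results are Theorem~\ref{thm:dim} and
Corollary~\ref{cor:Q}. Our bound $d(g,s)$ is not effective, so we
cannot name an individual curve in Theorem~\ref{thm:C}. In
Theorem~\ref{thm:B} the dimension is $2g$ for $g=4,5,6$. For $g\geq7$
we do not decide between the two values.

Section~\ref{sec:prel} collects the known results that we need. In
Section~\ref{sec:bound} we prove Theorem~\ref{thm:A}. The logarithmic
Bogomolov--Miyaoka--Yau inequality is a standard tool for bounding the
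singularities of plane curves (cf.\ \cite{OZ}, \cite{FZ}, \cite{To}).
We use it to bound the degree of the exceptional divisor of the
resolution of $\Gamma$ with respect to the adjoint system of $C$. This
leaves a bounded family of configurations. Whether a configuration
leads back to a plane model then depends only on its intersection
numbers.

Sections~\ref{sec:reg} and~\ref{sec:irreg} contain the count of moduli.
It depends on the cyclic cover of the plane branched along $\Gamma$
(cf.\ \cite{Li}). If this cover is regular, we use the periods of a
multivalued volume form, by means of the logarithmic de Rham complexes
of \cite{EV}. For smooth quartics these are the periods studied by
Kond\=o \cite{Kon}. If the cover is irregular, we use the foliation
defined by a holomorphic $1$-form. We count the zeros of the form with
its Koszul complex, as in \cite{GL}, and treat deformations along the
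leaves in the spirit of \cite{GM}. In Section~\ref{sec:general} we
deduce Theorems~\ref{thm:B} and~\ref{thm:C}, and
Section~\ref{sec:ex} contains examples.

\section{Preliminaries}\label{sec:prel}

\begin{notation}\label{not:basic}
Let $\Gamma=\{\Phi=0\}\subset\PP^2$ be an irreducible curve of degree
$d$ and geometric genus $g\geq2$, so that $d\geq4$. Let $S\to\PP^2$ be
the minimal sequence of blow-ups for which the reduced total transform
$D$ of $\Gamma$ has simple normal crossings. We write $D=C+E$, where
$C$ is the strict transform of $\Gamma$, and $K=K_S$. The surface
$U=S\setminus D=\PP^2\setminus\Gamma$ is affine, and its topological
Euler number is
\[
e(U)=2g+1+s(\Gamma).
\]
\end{notation}

\begin{remark}\label{rem:basic}
A) As $S$ is rational, restriction gives an isomorphism
$H^0(K+C)\simeq H^0(K_C)$. Assume that $C$ is not hyperelliptic. Then
the image of $S$ under $|K+C|$ is unirational and contains the
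canonical curve, so it is a surface. Hence $K+C$ and $K+D$ are big.
Moreover, by Max Noether's theorem,
\begin{equation}\label{eq:noether}
H^0(2K+2C)\to H^0(2K_C)\ \text{ is surjective.}
\end{equation}

B) A hyperelliptic curve has the cuspidal model $y^2=p(x)$, where
$\deg p=2g+1$.

C) Let $\Gamma$ be cuspidal. By the structure of the resolution of a
plane branch, each component of $E$ meets the rest of $D$ in at most
three points, and each $(-1)$-curve in $E$ meets $C$.
\end{remark}

\begin{reminder}\label{rmd:surfaces}
A) If $K+D$ is big and $P$ is the positive part of its Zariski
decomposition, then
\begin{equation}\label{eq:bmy}
P^2\leq3e(U)
\end{equation}
(cf.\ \cite{KNS}, and also \cite[Corollary 2.5, Lemma 2.8]{Pa}).

B) Normal projective surfaces with an ample line bundle of given
Hilbert polynomial form a bounded family
(cf.\ \cite[Theorem 2.1.2]{Kol}).

C) Consider a dominant morphism from a smooth affine surface to a
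smooth curve, with connected general fibre. Then the Euler number of
any non-empty fibre is at least that of the general fibre
(cf.\ \cite{Su}, \cite{Gu}).
\end{reminder}

\begin{reminder}\label{rmd:foliations}
Let $\cF$ be a foliation with reduced singularities on a smooth
projective surface $W$, with tangent line bundle
$T_\cF=\cO(-K_\cF)$. The following results are due to Brunella,
McQuillan and Mendes (cf.\ \cite[Chapters 8, 9]{Br}, \cite{McQ} and the
summary in \cite[Section 2]{PS}).

A) Let $K_\cF$ be big. Then there is a birational morphism
$\rho:W\to W_0$ to a smooth surface, with induced foliation $\cF_0$,
such that $K_\cF-\rho^*K_{\cF_0}$ is effective and the negative part of
$K_{\cF_0}$ has normal crossings and coefficients $<1$. So
$H^1(W,\rho^*T_{\cF_0})=H^1(W_0,T_{\cF_0})=0$ by Kawamata--Viehweg
vanishing.

B) If $K_\cF$ is not big, one of the following holds:
\begin{itemize}
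\item[(i)] $\cF$ is a rational or an elliptic fibration, or a Hilbert
modular foliation, or birationally a finite quotient of the foliation
generated by a global vector field with isolated zeros. Then all
invariant algebraic curves have genus at most $1$.
\item[(ii)] $\cF$ is transverse to the general fibre of a rational or
an elliptic fibration.
\item[(iii)] $\cF$ is an isotrivial fibration of genus at least $2$.
\end{itemize}
\end{reminder}

\begin{convention}\label{conv}
Let $\mu(C)$ denote the transcendence degree over $\QQ$ of the point
$[C]\in M_g$. Any finite collection of varieties, morphisms and forms
constructed from $\Gamma$ is defined over a finitely generated
extension of $\Qb$. We {\it spread it out}: it is the fibre of a family
over a smooth $\Qb$-variety $T$, at a point $t_0\in T(\CC)$ which is
generic over $\Qb$. We shrink $T$ and enlarge its function field
whenever needed. So we may assume that smoothness, normal crossings,
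incidences and orders of vanishing persist in the family. By generic
smoothness, $\mu(C)$ is the rank of the Kodaira--Spencer map
$T_{t_0}T\to H^1(C,T_C)$.
\end{convention}

\section{Bounding the degree}\label{sec:bound}

In the first two results of this section $C$ is not hyperelliptic. We
write
\[
K+C=L+N_0,\qquad K+D=P+N
\]
for the Zariski decompositions, with positive parts $L$ and $P$. The
point of the next estimate is its second term.

\begin{proposition}\label{prop:ineq}
$L^2+\frac13\,L\cdot E\leq3e(U)$.
\end{proposition}

\begin{proof}
By \eqref{eq:bmy} it suffices to bound the left hand side by $P^2$. For
this we only use that $E$ is reduced and effective.

Suppose that $A$ is a $(-1)$-curve with $C\cdot A=P\cdot A=0$. Then
$(K+C)\cdot A<0$, so $A$ is a component of $N_0$ and $L\cdot A=0$. If
we contract $A$, both $L$ and $P$ descend and remain the positive
parts, and $L^2$, $P^2$ and $L\cdot E$ do not change. So we may assume
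that there is no such curve.

Then $(K+C)\cdot A\geq0$ for each component $A$ of $N$. Indeed, this is
clear for $A=C$. For $A\neq C$ we have $A^2<0$ and $P\cdot A=0$, and
$(K+C)\cdot A<0$ would make $A$ a $(-1)$-curve disjoint from $C$.

Put $Q=E-N$, so that $P=K+C+Q$. We get $Q\cdot A\leq0$ for all
components $A$ of $N$. Write $Q=Q^+-Q^-$ with effective divisors
without common component. As $Q^-$ is supported on $N$, we have
$0\geq Q\cdot Q^-\geq-(Q^-)^2$, whence $Q^-=0$. So $Q$ is effective.

Let $A$ be a component of $E$ with $L\cdot A>0$, and let $q$ be its
coefficient in $Q$. We claim that $q\geq\frac13$. If $A$ is not a
component of $N$, then $q=1$. Otherwise put $b=-A^2>0$ and
$m=(K+C)\cdot A$. As $A$ is not a component of $N_0$, the integer $m$
satisfies $m\geq L\cdot A>0$. Also $m\geq K\cdot A\geq b-2$, and
therefore $b\leq3m$. Now $0=P\cdot A\geq m-qb$ gives the claim.

Finally $P-L$ is effective, because $P$ is the largest nef divisor
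below $K+D$. Hence
\[
P^2\geq P\cdot L=L^2+Q\cdot L\geq L^2+\tfrac13\,L\cdot E.\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:bounded}
There is a birational morphism $S\to\bar S$ to a normal surface, which
embeds $C$, with the following property. Let $\bar E$ be the union of
the curves in the image of $E$. For fixed $g$ and $s(\Gamma)\leq s$,
the triples $(\bar S,C,\bar E)$ belong to a bounded family.
\end{corollary}

\begin{proof}
Contract successively $(-1)$-curves $A$ with $C\cdot A\leq1$, until
none is left. The curve $C$ stays smooth. On the resulting surface
$S_0$ the effective divisor $K_{S_0}+C$ is nef, since a curve on which
it is negative would be a $(-1)$-curve disjoint from $C$. Its pull-back
to $S$ differs from $K+C$ by an effective exceptional divisor, and so
is $L$. By the Hodge index theorem, the curves orthogonal to
$K_{S_0}+C$ are $(-2)$-curves disjoint from $C$. Contracting them we
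get a surface $\bar S$ with rational double points, on which $L$ is an
ample Cartier divisor. We have
\[
\chi(\bar S,mL)=1+\tfrac12m^2L^2-\tfrac12m(L^2-2g+2).
\]
By Proposition~\ref{prop:ineq} only finitely many such polynomials
occur. By Reminder~\ref{rmd:surfaces}~B) a fixed multiple of $L$ embeds
$\bar S$ in a fixed projective space. The degrees of $\bar S$, $C$ and
$\bar E$ are bounded, because $L^2$, $L\cdot C=2g-2$ and $L\cdot E$
are.
\end{proof}

The number of blow-ups in $S\to\bar S$ is not bounded. We shall not
need to bound it, because these blow-ups can be imitated on all members
of a family.

\begin{definition}
A) A {\it marked surface} $(Y,\Delta)$ is a smooth rational projective
surface $Y$ with a simple normal crossing divisor
$\Delta=\Delta_0+\dots+\Delta_l$, whose irreducible components are
numbered. Its {\it type} consists of $b_2(Y)$, the genera of the
$\Delta_i$ and the numbers $\Delta_i\cdot\Delta_j$.

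B) We say that $(Y,\Delta)$ {\it yields} the plane curve $\Gamma$ if
there are a smooth surface $W$ and birational morphisms
$\sigma:W\to Y$ and $\tau:W\to\PP^2$ with two properties. First, $\tau$
maps the strict transform of $\Delta_0$ onto $\Gamma$. Second, each
curve contracted by $\tau$ is either $\sigma$-exceptional or the strict
transform of some $\Delta_i$.
\end{definition}

\begin{lemma}\label{lem:transfer}
If $(Y,\Delta)$ yields $\Gamma$, then each marked surface
$(Y',\Delta')$ of the same type yields a curve $\Gamma'$ with
$\deg\Gamma'=\deg\Gamma$ and $s(\Gamma')=s(\Gamma)$.
\end{lemma}

\begin{proof}
Factor $\sigma$ into blow-ups of points. The first centre lies on no,
one or two components of $\Delta$. As the types agree, there is a point
of $Y'$ which lies on precisely the corresponding components of
$\Delta'$. Blow up both points and add the exceptional curves to the
markings. The new marked surfaces again have the same type. So, by
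induction, we may assume that $W=Y$.

Now $\tau$ is a sequence of contractions of $(-1)$-curves, each of
which is the image of some $\Delta_i$. An irreducible curve $A$ on a
smooth surface is a $(-1)$-curve if and only if its self-intersection
and its canonical degree are both $-1$. At each stage these numbers are
determined by the type. So the corresponding contractions can be
performed on $Y'$. They lead to a smooth rational surface with $b_2=1$,
that is, to $\PP^2$. Let $\Gamma'$ be the image of $\Delta'_0$. Then
$\Gamma'^2=\Gamma^2$. Moreover $s(\Gamma)=\sum(J\cdot\Delta_0-1)$,
where $J$ runs through those connected components of the reduced
exceptional divisor of $\tau$ which meet $\Delta_0$. The same sum
computes $s(\Gamma')$.
\end{proof}

\begin{theorem}\label{thm:constr}
The set $M_g(s)$ is constructible, and each of its members has a plane
model with $s(\Gamma)\leq s$ whose degree is bounded in terms of $g$
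and $s$.
\end{theorem}

\begin{proof}
By Remark~\ref{rem:basic}~B) the hyperelliptic locus lies in $M_g(s)$,
with models of degree $2g+1$. Consider all the triples
$(\bar S,C,\bar E)$ which come from plane models with
$s(\Gamma)\leq s$ of non-hyperelliptic curves of genus $g$.

Given such a triple, let $Y\to\bar S$ be any log resolution of
$(\bar S,C+\bar E)$. Let $\Delta$ consist of $\Delta_0=C$, the strict
transform of $\bar E$ and all exceptional curves. Then $(Y,\Delta)$
yields $\Gamma$. Indeed, let $W$ dominate both $Y$ and $S$. A curve
contracted by $W\to\PP^2$ is either contracted by $W\to\bar S$ or
mapped onto a component of $\bar E$. In both cases its image in $Y$ is
a point or a component of $\Delta$.

By Corollary~\ref{cor:bounded} our triples correspond to points of a
scheme of finite type. Take a component of the Zariski closure of this
set of points. Choose a log resolution over its geometric generic
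point, extend it over a finite cover of a dense open subset, and
continue by Noetherian induction. We obtain finitely many irreducible
varieties $T_j$ with smooth families of marked surfaces. Each of our
triples has a log resolution among the fibres, and each family contains
such a resolution. (Rationality is preserved in smooth families of
surfaces.)

The type is constant on $T_j$. So, by Lemma~\ref{lem:transfer}, {\it
all} fibres over $T_j$ yield plane curves of one and the same degree,
with at most $s$ self-crossings. Therefore $M_g(s)$ is the union of the
hyperelliptic locus and the images of the finitely many morphisms
$T_j\to M_g$ given by $\Delta_0$. Both claims follow.
\end{proof}

\section{The case of a regular cyclic cover}\label{sec:reg}

In this section and the next, $\Gamma$ is cuspidal and $C$ is not
hyperelliptic. So $e(U)=2g+1$. Our aim is to show that $\mu(C)\leq2g$.
The surface $\tilde U=\{\Phi=1\}\subset\CC^3$ is a cyclic \'etale cover
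of $U$ of degree $d$. We first treat the case $H^1(\tilde U,\CC)=0$.

\begin{notation}
The multivalued form
\[
\omega=\Phi(x,y,1)^{-3/d}\,dx\wedge dy
\]
has neither zeros nor poles on $U$, and becomes single valued on
$\tilde U$. Let $a_i-1\in\QQ$ be its order along the component $D_i$ of
$D$. We call $a_i$ the {\it exponent} of $D_i$. The exponent of $C$ is
$1-3/d$, which is not an integer, and
\begin{equation}\label{eq:K}
K\sim_\QQ\sum(a_i-1)D_i.
\end{equation}
Let $\cM\simeq\cO(-K-D)$ be the sheaf of multivalued functions obtained
by evaluating $\omega$ on sections of $\bigwedge^2T_S(-\log D)$. Where
$D=\{xy=0\}$, with exponents $a$ and $b$, we have $\cM=x^ay^b\cO$.
Where $D=\{x=0\}$, the same holds with $b=0$. Exterior differentiation
makes $\cK^\bullet=\Omega^\bullet_S(\log D)\otimes\cM$ a complex, with
\[
\cK^0\simeq\cO(-K-D),\qquad\cK^1\simeq T_S(-\log D),\qquad
\cK^2=\cO\,\omega .
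\]
Here a vector field $v$ corresponds to the $1$-form $\iota_v\omega$.
\end{notation}

\begin{lemma}\label{lem:hyper}
If $H^1(\tilde U,\CC)=0$, then $\dim\HH^2(\cK^\bullet)=2g+1$.
\end{lemma}

\begin{proof}
By Riemann--Roch the Euler characteristic of $\cK^\bullet$ is
$c_2(\Omega^1_S(\log D))=e(U)$. So we must show that $\HH^i=0$ for
$i\neq2$. For $i=0,4$ this follows from $H^0(-K-D)=H^2(\cO)=0$.

By duality (cf.\ \cite[Appendix A]{EV}), $\HH^3(\cK^\bullet)$ is dual
to $\HH^1(\Omega^\bullet_S(\log D)\otimes\cM')$, where
$\cM'=\cM^{-1}(-D)=\cO(K)\,\omega^{-1}$. As $H^0(K)=H^1(K)=0$, this is
the space of closed global sections $\eta$ of
$\Omega^1_S(\log D)\otimes\cM'$. By our hypothesis $\eta$ is exact on
the affine surface $\tilde U$. So $\eta=d(\kappa/\omega)$ with a
regular $2$-form $\kappa$ on $U$. The order of $\kappa/\omega$ along
$C$ is not an integer. Hence it equals the order of $\eta$ as a
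logarithmic form, and $\kappa$ has no pole along $C$. Thus $\kappa$ is
a holomorphic $2$-form on $\PP^2$, and $\eta=0$.

The hypothesis also gives $\HH^1(\cK^\bullet(*D))=0$. So it remains to
show that $\HH^0(\cK^\bullet(*D)/\cK^\bullet)=0$. An element of this
group is a polar part $f$ along $D$ whose differential has no polar
part. Expanding $f$ in monomials $x^iy^j$ with $i\in a+\mathbb Z$ and
$j\in b+\mathbb Z$, we see that only the monomial with $i=j=0$ can
occur. So, at each point where $f\neq0$, both $a$ and $b$ are integers
and the support of $f$ consists of the branches of $D$ with positive
exponent.

Assume that $f\neq0$, and let $J$ be its support. Then $J$ is a union
of components with $a_i\geq1$, and all other components which meet $J$
have integral exponent $a_i\leq0$. In particular $J$ is disjoint from
$C$. Put $Z=\sum_{D_i\subset J}(a_i-1)D_i\geq0$. By \eqref{eq:K} and
Remark~\ref{rem:basic}~C) we have $Z\cdot A\geq K\cdot A\geq0$ for all
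components $A$ of $J$. As $D$ is connected, the first inequality is
strict for some $A$. So $Z\neq0$ and $Z^2\geq0$. This is impossible,
because $Z$ is supported on $E$.
\end{proof}

\begin{proposition}\label{prop:regular}
If $H^1(\tilde U,\CC)=0$, then $\mu(C)\leq2g$.
\end{proposition}

\begin{proof}
Let $\Fil^p\subset\HH^2(\cK^\bullet)$ be the image of
$\HH^2(\cK^{\geq p})$. As $H^1(\cO)=0$, we have
\[
\Fil^2=\CC[\omega],\qquad
\Fil^1/\Fil^2=H^1(T_S(-\log D))\,/\,dH^1(-K-D).
\]
Spread out $(S,D)$ and $\Phi$. Let $V\subset\Fil^1/\Fil^2$ be the image
of $T_{t_0}T$ under the Kodaira--Spencer map of the pair $(S,D)$.

We claim that $\dim V\leq2g$. If $[\omega]\neq0$, this follows from
Lemma~\ref{lem:hyper}. Let $[\omega]=0$. As $t_0$ is generic, the class
of $\omega$ then vanishes in the relative hypercohomology over $T$, and
so do its Gauss--Manin derivatives. Let $\xi$ be a vector field on $T$,
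with local logarithmic lifts $\xi_i$. The derivative of $[\omega]$
along $\xi$ is represented by the \v Cech cocycle whose components are
the Lie derivatives $\mathcal L_{\xi_i}\omega$ and the forms
$\pm\iota_{\xi_i-\xi_j}\omega$ (cf.\ \cite{KO}). So it lies in
$\Fil^1$, and modulo $\Fil^2$ it is the Kodaira--Spencer class of
$\xi$, up to sign. Hence $V=0$ in this case.

The Kodaira--Spencer map of $C$ is obtained from that of $(S,D)$ by the
restriction $H^1(T_S(-\log D))\to H^1(T_C)$. So it suffices to show
that this restriction kills $dH^1(-K-D)$. Near a general point of $C$
choose coordinates with $\omega=x^{a-1}dx\wedge dy$. Then
$d(x^a\varphi)$ corresponds to the vector field
\[
x\varphi_y\,\partial_x-(a\varphi+x\varphi_x)\,\partial_y,
\]
whose restriction to $C$ is $-a\varphi\,\partial_y$. So
$\cK^0\to\cK^1\to T_C$ is a constant multiple of the natural map
$\cO(-K-D)\subset\cO(-K-C)\to T_C$. Finally $H^1(-K-C)\to H^1(T_C)$ is
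dual to the connecting map $H^0(2K_C)\to H^1(2K+C)$, which vanishes by
\eqref{eq:noether}.
\end{proof}

\section{The case of an irregular cyclic cover}\label{sec:irreg}

Now assume that $H^1(\tilde U,\CC)\neq0$ and $g\geq4$. We say that a
$1$-form {\it vanishes on} a curve if its pull-back to the
normalization of the curve is zero.

\begin{remark}\label{rem:cover}
A) For a divisor $n$ of $d$ let $U_n\to U$ be the intermediate cover of
degree $n$, with cyclic group $G$. Let $X$ be the minimal resolution of
the normalization of $S$ in $U_n$, with projection $\pi:X\to S$. The
divisor $\tilde D=X\setminus U_n$ has simple normal crossings. It
consists of a curve $\tilde C\simeq C$, which is fixed pointwise by
$G$, of covers of the components of $E$, and of rational curves over
the nodes of $D$.

The components other than $\tilde C$ are contracted in $\PP^2$. So
their intersection matrix is negative definite, and they are orthogonal
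to the pull-back of $\Gamma$, which has positive square. Hence the
components of $\tilde D$ are numerically independent, and
$H^1(X,\CC)=H^1(U_n,\CC)$. For $n=d$ we thus find a non-zero
holomorphic $1$-form which is an eigenvector of the covering group. Its
character is non-trivial, since $S$ is rational. {\it From now on $n>1$
is the order of this character.} So $X$ carries a holomorphic $1$-form
$\alpha\neq0$ on which $G$ acts by a faithful character $\chi$.

B) For a holomorphic $1$-form $\beta\neq0$ on a smooth projective
surface, the class of $i\beta\wedge\bar\beta$ is non-zero and has
square zero. So the Hodge index theorem gives:
\begin{equation}\label{eq:index}
\text{if $\beta$ vanishes on all components of a divisor $Z$, then }
Z^2\leq0.
\end{equation}
All holomorphic $1$-forms on $X$ vanish on $\tilde C$, since they have
no $G$-invariant part. Applying \eqref{eq:index} to the pull-back of
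$\Gamma$, we see that the Jacobians of the other components of
$\tilde D$ generate the Albanese variety of $X$. By
Remark~\ref{rem:basic}~C) these components are rational or are covers
of $\PP^1$ with at most three branch points. So they, and with them the
Albanese variety, are defined over $\Qb$.

Hence the total space of a spreading out of $X$ maps to a fixed abelian
variety. Pull back its $1$-forms and project to the $\chi$-eigenspace.
This shows that {\it we may choose $\alpha$ as the restriction of a
closed $1$-form $\tilde\alpha$ on the total space, defined over $\Qb$
and of character $\chi$.}

C) The surface $X$ is not ruled. Otherwise $\alpha$ would come from the
base of the ruling, and $\tilde C$ would lie in a fibre.
\end{remark}

\begin{notation}
Let $R$ be the union of those components $A$ of $E$ which are covered
by a curve $\tilde A\subset\tilde D$ on which $\alpha$ does not vanish.
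By Remark~\ref{rem:cover}~B) we have $R\neq\emptyset$. An isolated zero
of $\alpha$ which lies in $U_n$ is called a {\it free zero}. Let $r$ be
the number of $G$-orbits of free zeros.
\end{notation}

\begin{lemma}\label{lem:zeros}
\begin{itemize}
\item[(a)] Let $A$ be a component of $R$. Then $\pi$ is unramified
along $A$, and $A$ meets exactly three other components of $D$, along
each of which $\pi$ is ramified. The zeros of $\alpha|_{\tilde A}$ lie
over the three points of intersection.
\item[(b)] Each zero of $\alpha$ which is not free lies on a connected
complete curve $\Sigma\subset X$ on which $\alpha$ vanishes, and which
has a component fixed pointwise by a non-trivial element of $G$.
\end{itemize}
\end{lemma}

\begin{proof}
(a): As $\chi$ is faithful, no non-trivial element of $G$ fixes
$\tilde A$ pointwise. So $\pi$ is unramified along $A$, and the cyclic
cover $\tilde A\to A$ is branched precisely where $A$ meets a component
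along which $\pi$ is ramified. As $\tilde A$ has positive genus, there
are three such points, say $z=0,1,\infty$. Then
\[
\alpha|_{\tilde A}=p(z)\,z^{\theta_0-1}(z-1)^{\theta_1-1}dz
\]
with a polynomial $p$ and $0<\theta_0,\theta_1<1$. Regularity at
$\infty$ requires $\deg p<1-\theta_0-\theta_1$. So $p$ is constant.

(b): As $U_n$ is affine, the connected component of the zero set of
$\alpha$ through the given point meets $\tilde D$. By (a) it does so at
a point over $D-R$. Let $J$ be the corresponding connected component of
$D-R$, and add the connected component of $\pi^{-1}(J)$ through this
point. We get a connected curve $\Sigma$ on which $\alpha$ vanishes,
and whose image contains $J$. As $D$ is connected, $J$ meets $R$. So by
(a) it has a component along which $\pi$ is ramified.
\end{proof}

\begin{lemma}\label{lem:count}
$r\leq2g$.
\end{lemma}

\begin{proof}
Consider the complex $(\Omega^\bullet_X(\log\tilde D),\alpha\wedge)$.
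Let $Z$ be the divisorial part of the zero scheme of $\alpha$, viewed
as a section of $\Omega^1_X(\log\tilde D)$. Then $\alpha$ vanishes on
the components of $Z$, and $\tilde C$ is one of them. The cohomology
sheaves of the complex are $\cH^0=0$, $\cH^1=\cO_Z(Z)$ and the
restriction $\cH^2$ of $\cO(K_X+\tilde D)$ to the zero scheme.

As $U_n$ is affine, $H^q(\Omega^p_X(\log\tilde D))=0$ for $p+q>2$
(cf.\ \cite{De}). So the third hypercohomology of the complex, which is
$H^1(\cH^2)$, vanishes. Its Euler characteristic is $e(U_n)$, and
therefore
\begin{equation}\label{eq:koszul}
h^0(\cH^2)=n(2g+1)-\tfrac12\,Z\cdot(K_X-Z).
\end{equation}

By Remark~\ref{rem:cover}~C) there is a birational morphism
$\rho:X\to X_0$ to a smooth surface with $K_{X_0}$ nef. Put
$Z_0=\rho_*Z$. Write $K_X=\rho^*K_{X_0}+\sum\epsilon_i$ and
$Z=\rho^*Z_0+\sum m_i\epsilon_i$, where the $\epsilon_i$ are the total
transforms of the exceptional curves and $m_i\in\mathbb Z$. By
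\eqref{eq:index}, applied on $X_0$,
\[
Z\cdot(K_X-Z)=Z_0\cdot K_{X_0}-Z_0^2+\sum m_i(m_i-1)\geq0 .
\]

Each of the $nr$ free zeros supports a non-zero section of $\cH^2$. The
pull-back of a non-zero section of $K+C$ gives a further section, which
is non-zero along $\tilde C$. So \eqref{eq:koszul} yields
$nr+1\leq n(2g+1)$.
\end{proof}

\begin{proposition}\label{prop:leaves}
Either $\mu(C)\leq r$, or the foliation defined by $\alpha$ is an
isotrivial fibration of genus at least $2$.
\end{proposition}

\begin{proof}
Blow up zeros of $\alpha$ until all level sets of its local primitives
have normal crossings. On the resulting surface $W$ the form $\alpha$
defines a foliation $\cF$ with reduced singularities, and
$\tilde C\subset W$ is invariant.

Suppose that $K_\cF$ is not big. Case (i) of
Reminder~\ref{rmd:foliations}~B) is excluded by the genus of
$\tilde C$. In case (ii) the transverse fibration is elliptic, since
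$X$ is not ruled. The curve $\tilde C$ meets its general fibre in a
non-empty finite set, which is preserved by the monodromy of $\cF$. So
this monodromy is a finite group, and the general leaves are copies of
the corresponding Galois cover of the base. Thus $\cF$ is an isotrivial
fibration in cases (ii) and (iii). Its genus is at least $2$, as
$\tilde C$ lies in a fibre.

Now let $K_\cF$ be big, and spread out $W\to X$ together with the zeros
of $\alpha$. At a zero $p$ of $\alpha$ on $X$ or $W$, the covector
$\tilde\alpha(p)$ is the pull-back of a linear form $\lambda_p$ on
$T_{t_0}T$. Each zero on $W$ lies over a zero on $X$ with the same
linear form.

We claim that $\lambda_p=0$ if $p\in X$ is not free. Spread out the
curve $\Sigma$ of Lemma~\ref{lem:zeros}~(b). On the normalized family
of each component of $\Sigma$, the form $\tilde\alpha$ vanishes on the
fibres and hence is the pull-back of a form on $T$. Two components
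which meet have a common section, and so give the same form. On a
component which is fixed pointwise by a non-trivial element of $G$,
this form is zero. This proves the claim. Along an orbit of free zeros
the $\lambda_p$ are proportional. So all $\lambda_p$ vanish on a
subspace $\Xi\subset T_{t_0}T$ of codimension at most $r$.

Let $\xi\in\Xi$. We show that near each point $p\in W$ there is a lift
of $\xi$ which is killed by $\tilde\alpha$ and is tangent to the family
of curves $\tilde C$. This is clear if $p\notin\tilde C$ and
$\alpha(p)\neq0$. Otherwise there are local coordinates $(x,y,t)$ on
the total space in which a primitive of $\tilde\alpha$ has the form
\[
h=c(t)+x^ay^b,
\]
and in which the family of curves $\tilde C$, if it passes through $p$,
is $\{x=0\}$. To see this, consider the branches of the level set of
$h|_W$ through $p$. A branch which is multiple or equal to $\tilde C$
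belongs to an algebraic curve, which spreads out with the same
multiplicity. If there are such branches, then $h$ restricts to a
function $c(t)$ on them, and we divide $h-c(t)$ by the appropriate
powers of their equations. The quotient is a unit or a further
coordinate. If there are none, we use the Morse lemma with parameters.

If $p\in\tilde C$, then $dc=0$, because $G$ acts trivially on the
family of curves $\tilde C$. Otherwise $dc(t_0)=\lambda_p$. In both
cases the lift of $\xi$ which keeps $x$ and $y$ constant is as
required.

The differences of these lifts form a cocycle in $T_\cF$, whose image
in $H^1(\tilde C,T_{\tilde C})$ is the Kodaira--Spencer class of $\xi$.
In the notation of Reminder~\ref{rmd:foliations}~A), the map
$T_\cF\to T_{\tilde C}$ factors through $\rho^*T_{\cF_0}$, because a
vector field tangent to $\rho(\tilde C)$ lifts to the normalization of
this curve. As $H^1(\rho^*T_{\cF_0})=0$, the Kodaira--Spencer map of
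$C$ vanishes on $\Xi$. So $\mu(C)\leq r$.
\end{proof}

\begin{proposition}\label{prop:isotrivial}
If the foliation defined by $\alpha$ is an isotrivial fibration of
genus at least $2$, then $\mu(C)\leq2g$.
\end{proposition}

\begin{proof}
The form $\alpha$ comes from the base $B$ of the fibration. So $B$ has
positive genus and the fibration is a morphism $X\to B$. The group $G$
acts faithfully on $B$ and fixes the image $y_0$ of $\tilde C$. We get
a fibration $f:S\to B/G=\PP^1$ with the same general fibre $F$. The
horizontal part of $D$ is $R$. Let $F_0$ be the fibre of $f$ which
contains $C$.

Let $H\subset\operatorname{Aut}(F)$ be the monodromy group of the
smooth part of $f$, and let $B'\to\PP^1$ be the associated Galois
cover. It is branched only under singular fibres of $f$. The surface
$S$ is birational over $\PP^1$ to $V=(F\times B')/H$ (cf.\ \cite{Se}).
The singular points of $V$ are the images of the points with
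non-trivial stabilizer, and they are cyclic quotient singularities. As
$C$ is not rational, it is a reduced fibre of $V\to\PP^1$. So
$C=F/H_0$, where $H_0$ is the cyclic stabilizer of a point of $B'$.
Near this fibre the minimal resolution of $V$ is relatively minimal.
Hence $S\dashrightarrow V$ is a morphism near $F_0$.

The curve $F/H$ is dominated by $S$ and so is rational. Consider the
cover
\[
\varphi:C=F/H_0\to F/H\simeq\PP^1,
\]
of degree $k$ and with $b$ branch points. If $b\leq2g+3$, then
$\mu(C)\leq b-3\leq2g$. If $C$ is a double cover of a curve, then
$\mu(C)\leq2g-1$. So assume that neither holds.

{\it Step 1: $k=3$ and $b=2g+4$.} The point stabilizers of the
monodromy group of $\varphi$ are cyclic. Let $\gamma\neq1$ belong to
one of them. The number of fixed points of $\gamma$ is the index of
this stabilizer in the normalizer of $\langle\gamma\rangle$, and so is
a proper divisor of $k$. Hence each branch point contributes at least
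$k/4$ to the total ramification $2g-2+2k$. If each also contributes at
least $2$, then $b\leq(g-1)+8\leq2g+3$, contrary to our assumption. So
some branch point contributes $1$, and $k\leq4$. For $k=4$ the
monodromy group contains a transposition and is not the symmetric
group, so it is imprimitive and $C$ is a double cover. Hence $k=3$.
Now $b\geq2g+4$ forces $b=2g+4$, and all branch points are simple. In
particular $|H|\geq6$.

{\it Step 2: If a component $A$ of $R$ dominates $F/H$, then
$\mu(C)\leq2g$.} If a cyclic cover of $\PP^1$ has $l$ branch points,
the eigenspace of a faithful character in its first cohomology has
dimension $l-2$. As $H^1(B,\CC)$ injects into $H^1(\tilde A,\CC)$, the
cover $B\to\PP^1$ has three branch points, say $0,1,\infty$. The map
$\tilde A\to B$ ramifies only at zeros of $\alpha|_{\tilde A}$, and
these have non-trivial stabilizers by Lemma~\ref{lem:zeros}~(a). So
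$f|_A$ is branched only over $0,1,\infty$.

A singular fibre of $f$ over any other point gives a zero of $\alpha$
in a fibre of $X\to B$ with trivial stabilizer. By
Lemma~\ref{lem:zeros}~(b) this zero is free. So there are at most $r$
such fibres, and the components of $A\times_{\PP^1}B'$ are covers of
$\PP^1$ with at most $r+3$ branch points. Their normalizations are
therefore defined over an algebraically closed field of transcendence
degree at most $r$. One of them dominates $F$, and hence $C$. By the
theorem of de Franchis, $C$ is defined over the same field. So
$\mu(C)\leq r\leq2g$ by Lemma~\ref{lem:count}.

{\it Step 3: Some component of $R$ dominates $F/H$.} Assume the
contrary. Then $R$ is the strict transform of the reduced fibres of
$V\to F/H$ over a finite set $\Pi$. So $F^\circ=F\cap U$ is the
complement of the preimage of $\Pi$ in $F$. Let $b_1$ be the number of
branch points of $\varphi$ outside $\Pi$. By Riemann--Hurwitz,
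\begin{equation}\label{eq:fibre}
-e(F^\circ)\geq|H|\,\bigl((b-b_1)+\tfrac12b_1-2\bigr)
\geq6\,\bigl(b-\tfrac12b_1-2\bigr).
\end{equation}
Similarly $-e(B\setminus\{y_0\})=n\bigl(\sum(1-1/n_j)-1\bigr)$ with
certain integers $n_j\geq2$. This number is positive, hence at least
$n/6$. Reminder~\ref{rmd:surfaces}~C), applied to $U_n\to B$, gives
\[
n\,e(U)\geq e(B\setminus\{y_0\})\,e(F^\circ)+n\,e(F_0\cap U).
\]
(Empty fibres do no harm, as $e(F^\circ)<0$.) Together with
\eqref{eq:fibre} we get
\begin{equation}\label{eq:suzuki}
2g+1\geq b-\tfrac12b_1-2+e(F_0\cap U).
\end{equation}

The fibre $F_0$ is the union of $C$ and the one-dimensional fibres
$J_x$ of $S\to V$ over points $x\in C$. Each $J_x$ is a tree of smooth
rational curves. The two reduced fibres of $V$ through $x$ are
unibranch at $x$. So $J_x$ meets $C$ in one point and $R$ in at most
one point, and it misses $R$ if $\varphi(x)\notin\Pi$. As $D$ is
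connected, each connected component of the set $J_x\cap D$ contains one
of these points. Let $c\leq2$ be the number of these connected
components, and let $u$ be the number of curves in $J_x$ which do not
lie in $D$. Then
\[
e(J_x\cap U)=u+1-c\geq0,
\]
because $u=0$ implies $c=1$.

Now let $z\notin\Pi$ be a branch point of $\varphi$, and let $x$ be the
unramified point over $z$. The stabilizer in $H$ of a point of $F$ over
$x$ is non-trivial and lies in $H_0$. So $V$ is singular at $x$. Here
$c=1$. If we had $u=0$, then $J_x$ would be a connected component of
$E$ and would contract to a smooth point. So $e(J_x\cap U)\geq1$.
Altogether $e(F_0\cap U)\geq b_1$, and \eqref{eq:suzuki} gives the
contradiction $2g+1\geq b-2=2g+2$.
\end{proof}

\section{Curves which do not inject into the plane}\label{sec:general}

\begin{theorem}\label{thm:dim}
If $g\leq3$, every curve of genus $g$ injects into $\PP^2$. If
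$g\geq4$, then
\[
2g-1\leq\dim\overline{M_g(0)}\leq2g<\dim M_g .
\]
\end{theorem}

\begin{proof}
A curve of genus at most $3$ is hyperelliptic or a smooth plane curve.
So the first claim and the lower bound follow from
Remark~\ref{rem:basic}~B).

Let $g\geq4$ and $[C]\in M_g(0)$. Then $\mu(C)\leq2g$. This is clear if
$C$ is hyperelliptic. Otherwise it follows from Lemma~\ref{lem:count}
and Propositions~\ref{prop:regular}, \ref{prop:leaves}
and~\ref{prop:isotrivial}. By Theorem~\ref{thm:constr}, the set
$M_g(0)$ contains a dense open subset of each component of its closure.
If this component has dimension $m$, the open subset contains a point
with $\mu(C)\geq m$. So $m\leq2g$.
\end{proof}

\begin{corollary}\label{cor:Q}
Let $g\geq4$. If $g=2m-2$, let $\Lambda$ be the linear system of curves
of bidegree $(3,m)$ on $\PP^1\times\PP^1$. If $g=2m+1$, let $\Lambda$
be the linear system of plane curves of degree $m+3$ with multiplicity
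at least $m$ at $(0:0:1)$. Outside a proper closed subset of $\Lambda$,
the normalizations of the members have genus $g$ and admit no injective
morphism to $\PP^2$. In particular there are such curves defined over
$\QQ$.
\end{corollary}

\begin{proof}
By the classical description of trigonal curves, a general trigonal
curve of genus $g$ occurs in $\Lambda$. So the image of the rational
map $\Lambda\dashrightarrow M_g$ has dimension $2g+1$. By
Theorem~\ref{thm:dim}, a dense open subset of $\Lambda$ is mapped into
the complement of $\overline{M_g(0)}$. It remains to note that the
rational points of the projective space $\Lambda$ are Zariski dense.
\end{proof}

\section{Examples}\label{sec:ex}

Our first example shows that Theorem~\ref{thm:A} cannot be improved to
a bound for the degrees of all cuspidal models.

\begin{example}\label{ex:unbounded}
Let $p$ be a polynomial of degree $5$ with simple roots. The smooth
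affine curve $y^3=p(x)$ has genus $4$ and one place at infinity. The
same holds for its image under the automorphism
$(x,y)\mapsto(x,y+x^m)$. For $m\geq2$ the closure of this image is a
cuspidal model of degree $3m$ of one and the same non-hyperelliptic
curve.
\end{example}

The second example shows that the upper bound in
Theorem~\ref{thm:dim} is attained.

\begin{example}
Let $g\in\{4,5,6\}$. The plane quintics whose singularities are $6-g$
ordinary cusps form a family of dimension at least
$20-2(6-g)=2g+8$. Their normalizations are not hyperelliptic. We claim
that a given curve has only finitely many such models, up to projective
equivalence.

For $g=6$ the net of degree $5$ is unique. For $g=5$ it is residual to
the unique trigonal pencil. For $g=4$ it is $|K_C-p|$ for a point $p$.
In this last case, if $p$ is general, a trigonal divisor through $p$
contains two further distinct points, and these have the same image in
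the plane. So only finitely many $p$ give an injective map.

It follows that $\dim M_g(0)=2g$ for $g=4,5,6$. In particular, the
closure of the set of curves of genus $4$ which inject into the plane
has codimension one in $M_4$.
\end{example}

\end{document}
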